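# Eulerian triangulations and quadrangulations: the two-point function in arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the distance-dependent two-point function of Eulerian triangulations and of bipartite quadrangulations on orientable surfaces of all genera. It is a product of two sums over lattice paths, whose weights are ordinary map generating functions with no reference to distances. In the scaling limit we obtain the law of the distance between two random points of the Brownian surface of any genus, in terms of a planar Brownian bridge and of the formal solution of the Painlevé I equation.

## 1. Introduction

Exact results on maps come in two rather separate kinds. As long as distances are ignored, maps can be counted on surfaces of every genus, and the constants governing their asymptotic number are encoded by the Painlevé I equation [BC, BGR]. Once distances are recorded, nearly all explicit formulas concern the sphere.

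The basic metric quantity is the *distance-dependent two-point function*, which counts maps with two marks at a prescribed distance. Its planar scaling form was predicted in [AW]. Exact discrete expressions were given in [BDG], in particular for quadrangulations and for Eulerian triangulations with their oriented distance. They were later derived from continued fractions [BG, AB] and from a homographic recursion on slices. Guitter's treatment of Eulerian triangulations by the second method [G16] is our starting point.

Much less is known in positive genus. Large quadrangulations of fixed genus have a limiting distance profile [C10] and converge to the Brownian surface of that genus [BM]. The Marcus–Schaeffer bijection [CMS] expresses their two-point function as a sum over diagrams, whose number grows superexponentially with the genus. Guitter evaluated this sum for the torus in the scaling limit [G10]. To our knowledge, no closed expression has been found for genus two or more, nor for the discrete problem in any positive genus. (For the different regime where the genus is proportional to the size, see [L].)

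In this paper we solve the problem in every genus. There are three results.

- For Eulerian triangulations and for quadrangulations, the two-point function summed over all genera obeys an exact product formula (Theorem 1).
- In each genus, its dependence on the distance $k$ is rational in $k$ and $x^k$, where $x$ is the parameter of the planar solution (Theorem 2).
- The two-point functions of all Brownian surfaces are generated by one Feynman–Kac formula, whose potential is built from the Painlevé I series (Theorem 3).

The method replaces the planar recursion by a recursion for random matrices, in which distance plays the role of time. Its scalar version goes back to Dyson [D]. The idea that distance is the time of a stochastic dynamics for a matrix model comes from physics [IK, JR], as does the reduction of such a dynamics to free fermions [MP]. We also use orthogonal polynomials in the manner of [BIZ]. The new steps are the factorization of the two-point function and the evaluation of its two factors.

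Section 2 gives the definitions and the classical facts that we need. Section 3 sets up the matrix recursion (Section 3.1), computes its kernel (Section 3.2) and identifies the two-point function with a covariance (Section 3.3). Section 4 evaluates this covariance (Sections 4.1–4.3) and expands it by genus (Section 4.4). Section 5 deals with large maps, and Section 6 lists some open questions. Two facts about distance-independent series are derived in Appendix A.

## 2. Maps of arbitrary genus, two-point function and labeled maps

### 2.1. Basic definitions

Maps are connected and drawn on closed oriented surfaces, and $h$ denotes the genus. We treat two families together, distinguished by a parameter $\eta$.

- **$\eta=0$: Eulerian triangulations.** Faces are black or white triangles, and each edge is oriented with a black face on its left and a white face on its right. We require that the vertices can be colored in $\mathbb Z/3\mathbb Z$ so that the color increases by $1$ along each edge. This is automatic on the sphere. Distances are measured along oriented paths. The *size* is the number of black faces, and the *targets* are the black faces.
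- **$\eta=1$: bipartite quadrangulations.** Distances are graph distances. The *size* is the number of faces, and the *targets* are the edges.

Maps are rooted at an oriented edge, with its canonical orientation if $\eta=0$. The starting point of this edge is the *origin*. The distance of a target is the least distance from the origin to one of its vertices.

A map of size $n\ge1$ has $n+2-2h$ vertices. With a weight $z$ per unit of size and $N$ per vertex, the two-point function is
$$
C_k=\sum_{\text{rooted maps}}z^nN^{n+2-2h}\,\#\{\text{targets at distance}\ge k\}
=\sum_{h\ge0}N^{2-2h}\,C_k^{(h)}(g),\qquad g=zN. \tag{1}
$$
Targets at distance exactly $k$ are counted by $C_k-C_{k+1}$. This convention differs slightly from that of [G16], where the two marks are a bare vertex and an edge.

### 2.2. Well-labeled one-face maps

A one-face map is *well-labeled* if its vertices carry positive integers which differ by at most $1$ along edges, and if it is rooted at a corner with label $1$. The Marcus–Schaeffer bijection [CMS] sends rooted bipartite quadrangulations of genus $h$ with $n$ faces onto well-labeled one-face maps of genus $h$ with $n$ edges. Under this bijection:

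- vertices at distance $j\ge1$ become vertices with label $j$;
- edges between distances $j-1$ and $j$ become corners with label $j$;
- faces with distances $(j-1,j,j+1,j)$ become edges $(j,j+1)$, and faces with distances $(j-1,j,j-1,j)$ become edges $(j,j)$.

Eulerian triangulations fit into this picture as in the planar case [G16]. Along an oriented edge, the increment of the distance is at most $1$ and is congruent to $1$ modulo $3$. The increments around a face are therefore $1,1,-2$. Erasing the edges of increment $-2$ merges the triangles in pairs. It produces a quadrangulation with the same distances, all of whose faces are of the form $(j-1,j,j+1,j)$.

Conversely, in such a quadrangulation, orient the edges away from the origin and add in each face the diagonal from $j+1$ to $j-1$. All triangles are then cyclically oriented, which restores their colors.

Rooted Eulerian triangulations thus correspond to well-labeled one-face maps with no edge $(j,j)$. Their targets at distance $j-1$ correspond to the edges $(j,j+1)$.

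### 2.3. Classical generating functions

Define the distance-independent series $\tau(a,b)$ by
$$
\log\tau(a,b)=\sum_{\mathfrak m}\frac{z^{\text{edges}}\,a^{\text{vertices}}\,b^{\text{faces}}}{|\mathrm{Aut}\,\mathfrak m|}
=\sum_{h\ge0}z^{2h-2}F_h(za,zb). \tag{2}
$$
The sum runs over maps with at least one edge: properly vertex-bicolored maps if $\eta=0$, and all maps if $\eta=1$. Its coefficients are given by known quadratic recurrences [KZ, CC]. Each coefficient of $z$ is a polynomial in $a$ and $b$, so we may set
$$
\begin{aligned}
\alpha(a,b)&=(za)^{2-\eta}\,\frac{\tau(a+1,b)\,\tau(a-1,b)}{\tau(a,b)^2},\\
\beta(a,b)&=(za)^{2-\eta}\,\frac{\tau(a+1,b+\frac12)\,\tau(a-1,b-\frac12)}{\tau(a,b+\frac12)\,\tau(a,b-\frac12)},\\
\gamma(a)&=(za)^{3-\eta}\,\frac{\tau(a+1,a+1)\,\tau(a-1,a-1)}{\tau(a,a)^2}.
\end{aligned} \tag{3}
$$
For $a=b=N\to\infty$ at fixed $g$, these series tend to planar values $\alpha_0,\beta_0,\gamma_0$, computed in Appendix A:
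$$
\begin{array}{llll}
\eta=0:& g=p(1-2p),& (\alpha_0,\beta_0,\gamma_0)=\big(p^2(1-p)^2,\ p^2,\ p^3\big),& p=\dfrac{x}{(1+x)^2},\\[3mm]
\eta=1:& g=p(1-3p),& (\alpha_0,\beta_0,\gamma_0)=\big(p(1-2p),\ p,\ p^2\big),& p=\dfrac{x}{1+4x+x^2}.
\end{array} \tag{4}
$$
The last column defines the series $x=g+O(g^2)$. For $\eta=0$ it gives $g=x(1+x^2)/(1+x)^4$, the parametrization used in [G16].

## 3. A matrix recursion relation

Until Section 4.3, $N$ is a positive integer. All series are formal in $\sqrt z$ and in the variables $\xi,\xi_1,\dots,\xi_N$ introduced below. We allow division by a fixed power of $z$. Limits and continuity refer to the usual topology of formal series.

### 3.1. The decomposition

Let $G_j$ and $A_j$, $j\ge1$, be independent $N\times N$ matrices. The $G_j$ are GUE matrices with entries of variance $1$, and the $A_j$ have independent standard complex Gaussian entries. Let $J$ be the block tridiagonal matrix with
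$$J_{j,j}=\eta G_j,\qquad J_{j,j+1}=A_j,\qquad J_{j+1,j}=A_j^*.$$
The trace of the block $(J^{2n})_{1,1}$ is a sum over labeled $2n$-gons, and Wick's formula glues their sides in pairs. Hence $\mathbb E\operatorname{Tr}(J^{2n})_{1,1}$ counts the one-face maps of Section 2.2 with $n$ edges, with weight $N$ per vertex.

Decomposing a walk at its returns to its lowest level gives $\big((1-\sqrt zJ)^{-1}\big)_{1,1}=(1-X_1)^{-1}$, where
$$
X_j=\eta\sqrt z\,G_j+z\,A_j(1-X_{j+1})^{-1}A_j^*. \tag{5}
$$
The $X_j$ are identically distributed formal series. We identify conjugation-invariant series $F(X)$ with symmetric series in the eigenvalues $\xi_1,\dots,\xi_N$. The *kernel* of the recursion is
$$(\mathcal KF)(X)=\mathbb E\,F\big(\eta\sqrt z\,G+zA(1-X)^{-1}A^*\big).$$
For $S=\operatorname{Tr}X$ and $\Phi=\operatorname{Tr}(1-X)^{-1}$, we have $\mathcal KS=zN\Phi$.

Let us mark a target at distance $j-1$, with $j\ge2$. For $\eta=0$ we must mark a letter $A_j$, so we replace $X_j$ by $(1+s)X_j$ and keep the first order in $s$. For $\eta=1$ we must mark a visit to level $j$, so we replace $X_j$ by $X_j+s$. Put accordingly
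$$\mathcal D=\sum_i\xi_i^{1-\eta}\,\partial_{\xi_i}.$$
Averaging over the matrices of index less than $j$, and including a factor $N$ for the origin, we get
$$
C_{j-1}-C_j=N\,\mathbb E\big[(\mathcal D\mathcal K^{j-1}\Phi)(X_j)\big]=z^{-1}\,\mathbb E\big[(\mathcal D\mathcal K^{j}S)(X_j)\big],\qquad j\ge2. \tag{6}
$$

### 3.2. The kernel $\mathcal K$

Let $e_m=\exp(-\frac{\eta z}2\partial_\xi^2)\,\xi^m$. These are monomials for $\eta=0$ and Hermite polynomials for $\eta=1$. Define an operator in one variable by
$$
Te_m=m!\,z^m(1-\xi)^{N-1-m}. \tag{7}
$$
Since $T\xi^m=O(z^{m/2})$, it extends continuously to series in $\xi$. It maps the space $\mathcal V$ of polynomials of degree less than $N$ bijectively onto itself. Let $\delta$ be its determinant on $\mathcal V$, and let $\Delta=\det(\xi_i^{N-j})$. Then $T^{\otimes N}\Delta=\delta\Delta$. We claim that
$$
\Delta\,\mathcal KF=\delta^{-1}\,T^{\otimes N}(\Delta F). \tag{8}
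$$

By linearity and continuity it suffices to take $F=\det(e_{m_j}(\xi_i))/\Delta$, where $m_j=\lambda_j+N-j$ for a partition $\lambda$. The Laplacian on Hermitian matrices acts on invariant functions as $\Delta^{-1}\sum_i\partial_{\xi_i}^2\Delta$. Averaging over $G$ therefore turns $F$ into the Schur function $s_\lambda$. Next we use the classical identity [HSS]
$$\mathbb E\,s_\lambda(AYA^*)=s_\lambda(Y)\prod_j\frac{m_j!}{(N-j)!}.$$
For $Y=z(1-X)^{-1}$, the bialternant formula gives
$$s_\lambda(Y)=z^{|\lambda|}\,\frac{\det\big((1-\xi_i)^{N-1-m_j}\big)}{\det\big((1-\xi_i)^{j-1}\big)}.$$
Thus $\mathcal KF=\det(Te_{m_j}(\xi_i))/\det(Te_{N-j}(\xi_i))$, which is (8).

### 3.3. The two-point function as a covariance

Let $\langle\xi^m\rangle$ be the $m$-th moment of the exponential law of mean $z$ if $\eta=0$, and of the centered Gaussian law of variance $z$ if $\eta=1$. Put
$$\langle f\rangle_v=\langle(1-\xi)^{-v}f\rangle,\qquad (f,\tilde f)=\langle f\tilde f\rangle_N,\qquad B(f,\tilde f)=(f,T\tilde f).$$
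By (7),
$$
B(f,e_m)=m!\,z^m\langle f\rangle_{m+1}. \tag{9}
$$
Expanding $(1-\xi)^{-m-1}$ if $\eta=0$, and using $\langle e_nf\rangle=z^n\langle f^{(n)}\rangle$ if $\eta=1$, we find
$$
B(e_n,e_m)=\begin{cases}\displaystyle\sum_{j\ge0}\frac{(n+j)!\,(m+j)!}{j!}\,z^{n+m+j}&(\eta=0),\\[3mm] (n+m)!\,z^{n+m}\langle1\rangle_{n+m+1}&(\eta=1).\end{cases}
$$
Both expressions are symmetric in $n$ and $m$, so $T$ is symmetric for $(\cdot,\cdot)$.

Applying $\langle\cdot\rangle_N$ in each of the $N$ variables, define $\pi(F)=\langle\Delta^2F\rangle_N/\langle\Delta^2\rangle_N$. By (8), the recursion is reversible:
$$
\pi(F\,\mathcal K\tilde F)=\pi(\tilde F\,\mathcal KF). \tag{10}
$$
In particular $\pi(\mathcal KF)=\pi(F)$. Since $\mathcal KF=F(0)+O(\sqrt z)$, the series $\mathcal K^jF$ is independent of the $\xi_i$ up to $O(z^{j/2})$. Both $\pi$ and $F\mapsto\mathbb EF(X_1)$ are continuous, normalized and invariant under $\mathcal K$. Letting $j\to\infty$ shows that they coincide.

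On monomials one checks that $\langle(\xi^{1-\eta}f)'\rangle=z^{-1}\langle\xi f\rangle$. Apply this in each variable to $\Delta^2F\prod_i(1-\xi_i)^{-N}$ and sum over the variables. For $\eta=1$ we have $\mathcal D\Delta=0$. For $\eta=0$ the constant terms add up to $N+N(N-1)-N^2=0$. In both cases,
$$\pi(\mathcal DF)=\pi\big((z^{-1}S-N\Phi)F\big)=z^{-1}\pi\big((S-\mathcal KS)F\big).$$

Introduce the covariance $\Gamma_j=\pi(S\,\mathcal K^jS)-\pi(S)^2$, which tends to $0$ as $j\to\infty$. By (6) and (10), $C_{j-1}-C_j=z^{-2}(\Gamma_j-\Gamma_{j+1})$. Summing over $j>k$ gives
$$
C_k=z^{-2}\,\Gamma_{k+1},\qquad k\ge1. \tag{11}
$$

## 4. Computation of $\Gamma_k$ and solution of the recursion

### 4.1. A factorization

Let $D_{n,v}=\det(\langle\xi^{i+j}\rangle_v)_{0\le i,j<n}$. Let $Y$ be the $n\times n$ matrix $zAA^*$ if $\eta=0$, and $\sqrt z\,G$ if $\eta=1$. The eigenvalue densities of these ensembles and their Wick expansions [BIZ, LZ] give
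$$
\frac{D_{n,v}}{D_{n,0}}=\mathbb E\det(1-Y)^{-v}=\tau(n,v),\qquad \frac{D_{n+1,0}}{D_{n,0}}=(n!\,z^n)^{2-\eta}. \tag{12}
$$
Hence $\langle\cdot\rangle_v$ has monic orthogonal polynomials $P_{n,v}$, with squared norms $H_{n,v}=D_{n+1,v}/D_{n,v}$. We drop the index $v$ when $v=N$. Note that $H_n/H_{n-1}=\alpha(n,N)$.

Heine's formula reads $P_{n,v}=\mathbb E[\det(\xi-Y)\det(1-Y)^{-v}]/\tau(n,v)$. It shows that $P_n$ has total valuation $n$ in $(\sqrt z,\xi)$. Being also monic, the $P_n$ form a topological basis of the series in $\xi$ over $\mathbb Q[[\sqrt z]]$. In this basis $T$ has entries $T_{n,m}=B(P_n,P_m)/H_n$. As $T$ is symmetric and preserves $\mathcal V$, its matrix splits into two blocks, with indices $n<N$ and $n\ge N$.

Let $\Xi$ be obtained from $\Delta=\det(P_{N-j}(\xi_i))$ by replacing $P_{N-1}$ with $P_N$. Multiplying $\Delta$ by $S$ raises its top exponent by one, so $\Delta S-\Xi$ is a multiple of $\Delta$. Since $\Xi$ is orthogonal to $\Delta$, we have $\Xi=\Delta\,(S-\pi(S))$. Then (8) and Andréief's identity give
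$$
\Gamma_k=\delta^{-k}\,\frac{\langle\Xi\,(T^k)^{\otimes N}\Xi\rangle_N}{\langle\Delta^2\rangle_N}
=\frac{H_N}{H_{N-1}}\,(T^k)_{N,N}\ \delta^{-k}\det\big((T^k)_{n,m}\big)_{n,m\le N-2}.
$$
By Cramer's rule in $\mathcal V$, this is
$$
\Gamma_k=\alpha(N,N)\,(T^k)_{N,N}\,(T^{-k})_{N-1,N-1}, \tag{13}
$$
where $T^{-1}$ is the inverse of $T$ on $\mathcal V$.

### 4.2. A closed expression for the two blocks

Since $\langle f\rangle_v=\langle(1-\xi)f\rangle_{v+1}$, the polynomial $P_{n,v+1}$ is orthogonal for $\langle\cdot\rangle_v$ to all degrees up to $n-2$. Moreover $\langle P_{n,v+1}P_{n-1,v}\rangle_v=-H_{n,v+1}$. Therefore, for $n\ge1$,
$$
P_{n,v}=P_{n,v+1}+\beta(n,v+\tfrac12)\,P_{n-1,v}, \tag{14}
$$
where we used $H_{n,v+1}/H_{n-1,v}=\beta(n,v+\frac12)$, a consequence of (12). Applying $\langle\cdot\rangle_{v+1}$ to (14) and iterating gives $\langle P_{n,v}\rangle_{v+1}=D_{n+1,v+1}/D_{n,v}$.

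The diagonal polynomials $P_{n,n}$ are orthogonal for $B$. Indeed, for $m<n$, (9) gives
$$B(P_{n,n},e_m)=m!\,z^m\big\langle P_{n,n}(1-\xi)^{n-1-m}\big\rangle_n=0.$$
Their squared norms are
$$
\kappa_n=B(P_{n,n},e_n)=n!\,z^n\,\frac{D_{n+1,n+1}}{D_{n,n}},\qquad\text{so that}\qquad \frac{\kappa_n}{\kappa_{n-1}}=\gamma(n). \tag{15}
$$

Relation (14) lets us pass between the two bases. For $0\le l\le i$, consider the lattice paths from $(i,0)$ to $(l,l)$ made of unit steps going up or left. Give weight $1$ to up steps, and weight
$$\beta\big(N\pm m,\ N\pm(m'+\tfrac12)\big)$$
to the left step starting at $(m,m')$. Let $L^\pm_{i,l}$ be the total weight of these paths, and set
$$
\mathbf T^\pm_{i,j}=\sum_{l=0}^{\min(i,j)}L^\pm_{i,l}\,L^\pm_{j,l}\,\frac{\prod_{m=1}^l\gamma(N\pm m)}{\prod_{m=1}^i\alpha(N\pm m,N)},
\qquad Z_k^\pm=\big((\mathbf T^\pm)^k\big)_{0,0}. \tag{16}
$$
For the moment, the indices of $\mathbf T^-$ are restricted to be less than $N$.

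*▷ The block $n\ge N$.* Iterating (14) until the diagonal $n=v$ is reached gives $P_{N+i,N}=\sum_lL^+_{i,l}P_{N+l,N+l}$. Hence
$$T_{N+i,N+j}=\frac1{H_{N+i}}\sum_lL^+_{i,l}L^+_{j,l}\,\kappa_{N+l}=\frac{\kappa_N}{H_N}\,\mathbf T^+_{i,j}.$$

*▷ The block $n<N$.* Starting from $P_{n,n}$, iterate (14) until the line $v=N$ is reached. This gives $P_{n,n}=\sum_{n'}E_{n,n'}P_{n'}$, where $E_{n,n'}$ is a sum over paths from $(n,n)$ to $(n',N-1)$. Reverse these paths and apply the reflection $(a,b)\mapsto(N-1-a,N-1-b)$. We obtain $E_{N-1-l,\,N-1-i}=L^-_{i,l}$.

With $H$ and $\kappa$ viewed as diagonal matrices, $E\,(HT)\,E^{\mathsf t}=\kappa$. Thus $T^{-1}=E^{\mathsf t}\kappa^{-1}EH$, that is,
$$(T^{-1})_{N-1-j,\,N-1-i}=\sum_lL^-_{j,l}L^-_{i,l}\,\frac{H_{N-1-i}}{\kappa_{N-1-l}}=\frac{H_{N-1}}{\kappa_{N-1}}\,\mathbf T^-_{i,j}.$$

Inserting both blocks into (13) gives
$$
\Gamma_k=\alpha(N,N)\left(\frac{\gamma(N)}{\alpha(N,N)}\right)^kZ_k^+Z_k^-. \tag{17}
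$$

### 4.3. The two-point function

We now regard $N$ as an indeterminate and remove the restriction on the indices of $\mathbf T^-$. Then $Z_k^\pm$ is a sum over *configurations*. A configuration consists of nonnegative integers $i_0=0,i_1,\dots,i_k=0$ and, for each $1\le j\le k$, of two paths from $(i_{j-1},0)$ and $(i_j,0)$ to a common point $(l_j,l_j)$.

We check that the denominators in (16) cancel. Share each factor $\gamma$ equally between the two paths which meet at the corresponding point. Fix $j$ and $1\le m\le i_j$. Each of the two paths leaving $(i_j,0)$ either makes a left step from abscissa $m$, or ends at some $l\ge m$. By (3), each therefore contributes $z(N\pm m)$ to a power at least $(3-\eta)/2$. The factor $\alpha(N\pm m,N)$ removes only the power $2-\eta$.

The weight of a configuration thus lies in $\mathbb Q[N][[z]]$ and is divisible by $\prod_j\prod_{m\le i_j}z(N\pm m)$. So the sums converge formally. Moreover, for a positive integer $N$, the terms of $Z_k^-$ with some $i_j\ge N$ vanish. By (11) and (17), the following identity holds for all positive integers $N$, hence identically.

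**Theorem 1.** *For Eulerian triangulations ($\eta=0$) and bipartite quadrangulations ($\eta=1$), the two-point function (1), summed over all genera, is*
$$
\boxed{\;C_k=\frac{\gamma(N)^{k+1}}{z^2\,\alpha(N,N)^k}\;Z^+_{k+1}\,Z^-_{k+1},\qquad k\ge1,\;} \tag{18}
$$
*where $\alpha,\beta,\gamma$ are the distance-independent series (3) and $Z^\pm$ are the path sums (16).*

For instance, $Z_2^\pm=\sum_{i\ge0}\prod_{m=1}^i\beta(N\pm m,N\pm\frac12)^2/\alpha(N\pm m,N)$, and (18) gives
$$
\begin{aligned}
\eta=0:&\quad C_1=z^2N^4+10\,z^3N^5+z^4(81N^6+8N^4)+\cdots,\\
\eta=1:&\quad C_1=zN^3+13\,z^2N^4+z^3(144N^5+21N^3)+\cdots.
\end{aligned}
$$
These values, including the toroidal terms $8$ and $21$, agree with a direct count.

### 4.4. Expansion by genus

We expand in $\theta=1/N$ at fixed $g$. By (1) and (11), $g^2C_k^{(h)}=[\theta^{2h}]\,\Gamma_{k+1}$.

At $\theta=0$ the weights do not depend on the shifts, and $L_{i,l}^\pm=\binom il\beta_0^{i-l}$. It is useful to let each step have its own parameters. We then have
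$$
\sum_{(i_j),(l_j)}\prod_{j=1}^k\binom{i_{j-1}}{l_j}\binom{i_j}{l_j}a_j^{i_{j-1}}\rho_j^{i_j}c_j^{l_j}=\frac1{w_k}, \tag{19}
$$
where
$$
w_k=(\Lambda_k\cdots\Lambda_1)_{1,1},\qquad
\Lambda_j=\begin{pmatrix}1&-a_j\\ \rho_j&a_j\rho_j(c_j-1)\end{pmatrix}.
$$
Indeed, the sum over the first $j$ steps at fixed $i_j$ equals $v^{i_j}/u^{i_j+1}$, where $(u,v)^{\mathsf t}=\Lambda_j\cdots\Lambda_1(1,0)^{\mathsf t}$. This follows by induction from $\sum_i\binom ils^i=s^l/(1-s)^{l+1}$. The ratio $v/u$ obeys a homographic recursion, as in [G16].

The planar weights correspond to $a_j=1$, $\rho_j=\rho:=\beta_0^2/\alpha_0$ and $c_j=\gamma_0/\beta_0^2$. By (4), the common matrix $\Lambda$ then has eigenvalues $\lambda$ and $x\lambda$, with $x\lambda^2=\gamma_0/\alpha_0$, and $w_k=\lambda^k(1-x^{k+2-\eta})/(1-x^{2-\eta})$. Therefore
$$
C_k^{(0)}=\frac{\alpha_0}{g^2}\;\frac{x^{k+1}\,(1-x^{2-\eta})^2}{(1-x^{k+3-\eta})^2}. \tag{20}
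$$

At higher orders, Taylor's formula in (2) and (3) gives
$$
\alpha(N+m,N+m')=\alpha_0\exp\sum_{\nu\ge1}\theta^\nu\alpha_\nu(m,m'). \tag{21}
$$
Here $\alpha_\nu$ is a polynomial with coefficients in $\mathbb Q[[g]]$. We define $\beta_\nu$ and $\gamma_\nu$ in the same way, with $m'=m$ for $\gamma$.

We first show that $[\theta^\nu]L^\pm_{i,l}$ equals $\binom il\beta_0^{i-l}$ times a polynomial in $(i,l)$. After division by $\beta_0^{i-l}$, it is a combination of sums over paths with a bounded number of distinguished left steps. The summands are polynomials in the numbers of left and up steps of the segments between these steps.

Give weights $s$ and $s'$ to left and up steps. The generating function of a segment is obtained by applying $s\partial_s$ and $s'\partial_{s'}$ to $1/(1-s-s')$. It is therefore a combination of the series
$$\frac{s^as'^{\,b}}{(1-s-s')^{a+b+1}}.$$
Joining two segments by a left step preserves this form. The coefficient of $s^{i-l}s'^{\,l}$ in such a series is $\binom il$ times a polynomial, as required.

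It follows that $[\theta^\nu]Z_k^\pm$ is a finite combination of sums over positions $j_1<\dots<j_e$. Each summand is a derivative of $1/w_k$ with respect to the parameters at these positions. Such a derivative is a combination of products of $d$ matrix elements divided by $w_k^{d+1}$. Each matrix element is obtained from $(\Lambda^k)_{1,1}$ by replacing $\Lambda$ with fixed matrices at $j_1,\dots,j_e$.

After diagonalizing $\Lambda$, a gap of length $t$ between these positions contributes factors $(\lambda^dx^{d'})^t$ with $0\le d'\le d$. The sum over positions is thus $\lambda^{dk}$ times a polynomial in $k$ and $x^k$, of degree at most $d$ in $x^k$. Finally, the prefactor in (17) contributes its planar value times polynomials in $k$. We have proved:

**Theorem 2.** *For both families and every $h\ge1$, there is a polynomial $\Pi_h$ in two variables, with coefficients in $\mathbb Q((x))$, such that for all $k\ge1$*
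$$
C_k^{(h)}=C_k^{(0)}\;\Pi_h\!\left(k,\ \frac1{1-x^{k+3-\eta}}\right). \tag{22}
$$

The proof computes $\Pi_h$ in finitely many steps from $x$ and derivatives of $F_0,\dots,F_h$.

## 5. Distance statistics in large maps

### 5.1. Definition of the scaling functions

From now on $\eta=1$. The number of rooted bipartite quadrangulations of genus $h$ with $n$ faces equals the number of rooted maps of genus $h$ with $n$ edges. It is asymptotic to $t_h\,n^{5(h-1)/2}12^n$, with $t_h>0$ [BC]. Set
$$
U(\mu)=\sum_{h\ge0}u_h\,\hbar^{2h}\mu^{(1-5h)/2},\qquad u_h=-\tfrac14\,\Gamma\!\left(\tfrac{5h-1}2\right)t_h.
$$
The known recurrence for the $t_h$ (see [BGR], or equation (2) of [C19]) says that $U$ solves the Painlevé I equation
$$
U^2-\frac{\hbar^2}{12}\,U''=\mu,\qquad U=\sqrt\mu-\frac{\hbar^2}{96\mu^2}-\cdots. \tag{23}
$$

Take a uniform rooted quadrangulation of genus $h$ and size $n$, with distances divided by $n^{1/4}$ and the uniform measure on vertices. It converges in law, in the Gromov–Hausdorff–Prokhorov sense, to the Brownian surface of genus $h$ [BM]. (Distances in [BM] carry an extra factor $(9/8)^{1/4}$.) Let $\mathbf d_h$ be the distance between two independent uniform points of this surface. For $h\ge1$, its law is determined by the Laplace transform in the area
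$$
\mathcal F_h(r,\mu)=t_h\int_0^\infty \mathcal A^{(5h-3)/2}\,e^{-\mu\mathcal A}\;\mathbb P\big(\mathcal A^{1/4}\mathbf d_h>r\big)\,d\mathcal A. \tag{24}
$$

Fix $r,\mu>0$, and let $\epsilon\to0$ with
$$g=\tfrac1{12}(1-\mu\epsilon^4),\qquad \epsilon k\to r.$$
The root and a uniform target are two independent uniform edges. A uniform edge can be coupled with a uniform vertex at bounded distance from it, with probability $1-O(1/n)$ [C19, Section 2.3]. The rescaled distance of the target therefore converges in law to $\mathbf d_h$. There are $2n$ targets, so dominated convergence with $\mathcal A=\epsilon^4n$ gives
$$
\epsilon^{10h-2}\,C_k^{(h)}(g)\longrightarrow2\,\mathcal F_h(r,\mu),\qquad h\ge1. \tag{25}
$$

### 5.2. Scaling limit of the path sums

*▷ The weights.* Let $\partial$ be any partial derivative of order $d\ge2$, with $(h,d)\ne(0,2)$. We show in Appendix A that
$$
\epsilon^{10h+4d-10}\,g^{2h+d-2}\,(\partial F_h)(g,g)\longrightarrow-2^{1-d}\Big(-\frac{d}{d\mu}\Big)^{d-2}u_h\,\mu^{(1-5h)/2}. \tag{26}
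$$

Write $U(\mu-\hbar\sigma)=\sum_\nu\hbar^\nu U_\nu(\sigma)$. Each $U_\nu$ is a polynomial in $\sigma$. In (21), the order $\theta^\nu$ collects the derivatives of $F_h$ with $2h+d-2=\nu$. The limit in (26) depends on $\partial$ only through $d$. So, to leading order, the Taylor terms of order $d$ of $\log\tau(N+m,N+m')$ combine into a multiple of $(\frac{m+m'}2)^d/d!$.

On terms of top degree, the three second differences in (3) act as $\partial_m^2$, $\partial_m(\partial_m+\partial_{m'})$ and $(\partial_m+\partial_{m'})^2$. They produce the factors $\frac14$, $\frac12$ and $1$. The prefactors $za=g(1+\theta m)$ contribute to $\alpha_\nu,\beta_\nu,\gamma_\nu$ only $O(|m|^\nu)$, which is negligible. Hence, uniformly in $m$ and $m'$,
$$
\epsilon^{5\nu-2}\,(\alpha_\nu,\beta_\nu,\gamma_\nu)=-\big(\tfrac12,\,1,\,2\big)\,U_\nu\Big(\epsilon\,\frac{m+m'}2\Big)+o(1)\,\big(1+\epsilon|m|+\epsilon|m'|\big)^\nu. \tag{27}
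$$

*▷ A probability measure on configurations.* Since $\gamma_0=\beta_0^2$, the planar weight of a configuration is $\rho^{\sum i_j}$, with $\rho=x/(1+x)^2<\frac14$. Let $\mathbf E$ be the expectation for the normalized weights. Order by order in $\theta$,
$$
Z_k^+=\frac1{w_k}\;\mathbf E\exp\sum_{\nu\ge1}\theta^\nu W_\nu, \tag{28}
$$
where $W_\nu$ is the sum of the terms $\beta_\nu$, $\gamma_\nu$ and $-\alpha_\nu$ over the factors of the configuration.

This formal identity also holds numerically. For complex $|g|<\frac1{12}$, we have $|\rho|<\frac14$ and the series $(\partial F_h)(g,g)$ converge. The $W_\nu$ grow polynomially in $\sum i_j$, and $1/w_k$ has radius of convergence greater than $\frac14$ as a series in $\rho$. The sums over configurations therefore converge locally uniformly in this disk.

*▷ Moments of the $i_j$.* Here we use the classical link between loop ensembles and squared Gaussian fields [LJ]. For $a_j=c_j=1$, the quantity $w_k$ in (19) is the tridiagonal determinant $\det(1-K)$ of size $k$. The matrix $K$ has zero diagonal and $K_{j,j+1}K_{j+1,j}=\rho_j$. Take $K_{j+1,j}=\sqrt\rho$ and $K_{j,j+1}=\sqrt\rho\,(1+s_j)$, and let $K_0$ be the value at $s=0$. Then
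$$
\mathbf E\prod_{j=1}^{k-1}(1+s_j)^{i_j}=\frac1{\det\big(1-\operatorname{diag}(s)\,\mathsf G\big)},\qquad \mathsf G_{j,j'}=\sqrt\rho\,\big((1-K_0)^{-1}\big)_{j+1,j'}.
$$
By MacMahon's master theorem, the joint factorial moments of the $i_j$ are permanents formed from $\mathsf G$.

Write $x=e^{-2\varphi}$. By (4), $\varphi\sim\omega\epsilon$, where $\omega=\sqrt{3/2}\,\mu^{1/4}$. For $j\le j'$,
$$\sqrt\rho\,\big((1-K_0)^{-1}\big)_{j,j'}=\frac{\sinh(j\varphi)\,\sinh((k+1-j')\varphi)}{\sinh\varphi\,\sinh((k+1)\varphi)}.$$
Hence $\epsilon\,\mathsf G_{j,j'}-\mathcal G(rj/k,rj'/k)\to0$ uniformly, where $\mathcal G$ is symmetric and
$$
\mathcal G(s,t)=\frac{\sinh(\omega s)\,\sinh(\omega(r-t))}{\omega\sinh(\omega r)},\qquad 0\le s\le t\le r. \tag{29}
$$

Let $\phi$ be the centered, circularly symmetric complex Gaussian process with covariance $\mathcal G$. The moments of $|\phi|^2$ are the permanents formed from $\mathcal G$. Ordinary and factorial moments differ by terms of lower order. Thus *the joint moments of the $\epsilon i_j$ converge to those of the $|\phi_{rj/k}|^2$, uniformly in the positions*. In particular, in every $L^q$ with $q<\infty$ and uniformly in $j$, the variable $\epsilon i_j$ is bounded and $\epsilon(i_j-i_{j-1})$ tends to $0$.

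*▷ The paths.* Condition on all the $i_j$, and consider step $j$, with $i=i_{j-1}$ and $i'=i_j$. Follow its first path forwards and its second path backwards, and record the sum $m+m'$ of the coordinates. This is a bijection onto the $\pm1$ walks from $i$ to $i'$ of length $i+i'$. The resulting walk is therefore uniformly distributed.

We apply Hoeffding's inequality for sampling without replacement [H] and a union bound. The walk deviates from its linear interpolation by more than $t$ with probability at most $2(i+i')e^{-t^2/(2(i+i'))}$. Let $\vartheta_j$ be its maximal deviation from $i$. By the previous paragraph, $\epsilon\vartheta_j\to0$ in every $L^q$, uniformly in $j$. Note that $|2l_j-i|\le\vartheta_j$ and $|i'-i|\le\vartheta_j$.

Put $\sigma=\epsilon i/2$. By (27), step $j$ makes the following contributions to $\epsilon^{5\nu}W_\nu$:

- the $i+i'-2l_j$ factors $\beta$ give $-2\epsilon\,\sigma\,U_\nu(\sigma)$;
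- the $l_j$ factors $\gamma$ give $-2\epsilon\int_0^\sigma U_\nu$;
- the $i$ factors $1/\alpha$ give $\epsilon\int_0^\sigma U_\nu$.

The error is at most $\epsilon\,\big(o(1)+O(\epsilon\vartheta_j)\big)(1+\epsilon i+\epsilon i')^{\nu+1}$. This leads us to the potential
$$
V(\sigma)=2\sigma\,U(\mu-\hbar\sigma)+\int_0^\sigma U(\mu-\hbar s)\,ds=\sum_{\nu\ge0}\hbar^\nu V_\nu(\sigma). \tag{30}
$$
There are $O(1/\epsilon)$ steps, so the inequalities of Hölder and Minkowski give
$$\epsilon^{5\nu}W_\nu+\epsilon\sum_jV_\nu(\epsilon i_j/2)\longrightarrow0\quad\text{in every }L^q.$$
The $V_\nu$ are polynomials. The uniform convergence of moments thus shows that all joint moments of the $\epsilon^{5\nu}W_\nu$ converge to those of the integrals $-\int_0^rV_\nu(\frac12|\phi_t|^2)\,dt$.

*▷ The limit.* Let $\mathbf b$ be a planar Brownian bridge from $0$ to $0$ of duration $r$, with two independent standard coordinates. Define the formal series in $\hbar$
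$$
\Psi(\hbar)=\mathbb E\exp\Big(-\int_0^rV\big(\tfrac14|\mathbf b_t|^2\big)\,dt\Big). \tag{31}
$$
We have $V_0(\sigma)=2\omega^2\sigma$. By the Cameron–Martin formula, the weight $\exp(-\frac{\omega^2}2\int_0^r|\mathbf b_t|^2dt)$ has mean $\Psi(0)=\omega r/\sinh(\omega r)$, and it turns the law of $\mathbf b/\sqrt2$ into that of $\phi$. Setting $\theta=\hbar\epsilon^5$ in (28), we obtain coefficientwise
$$
w_kZ_k^+\longrightarrow\mathbb E\exp\Big(-\sum_{\nu\ge1}\hbar^\nu\int_0^rV_\nu\big(\tfrac12|\phi_t|^2\big)\,dt\Big)=\frac{\Psi(\hbar)}{\Psi(0)}. \tag{32}
$$
In $Z_k^-$ all shifts change sign. Since $U$ is even in $\hbar$, the same argument gives $w_kZ_k^-\to\Psi(-\hbar)/\Psi(0)$.

It remains to treat the prefactor in (17). By (27), its relative corrections are $O(k\epsilon^2)$ at each order in $\hbar$, so they vanish in the limit. Its planar value gives
$$
\alpha_0\,\frac{(\gamma_0/\alpha_0)^k}{w_k^2}=\frac{\alpha_0\sinh^2\varphi}{\sinh^2((k+1)\varphi)}\sim\frac{\epsilon^2}{9r^2}\,\Psi(0)^2.
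$$
Therefore $\epsilon^{10h-2}g^2C_k^{(h)}\to\frac1{9r^2}[\hbar^{2h}]\Psi(\hbar)\Psi(-\hbar)$. Comparison with (25) proves:

**Theorem 3.** *For every genus $h\ge1$ and all $r,\mu>0$, the two-point function (24) of the Brownian surface is*
$$
\boxed{\;\mathcal F_h(r,\mu)=\frac8{r^2}\,\big[\hbar^{2h}\big]\,\Psi(\hbar)\,\Psi(-\hbar),\;} \tag{33}
$$
*where $\Psi$ is the Brownian bridge expectation (31), whose potential (30) is built from the Painlevé I series (23).*

### 5.3. Explicit formulas

By scaling we may take $\mu=1$. Put $y=\sqrt{3/2}\,r$ and $c=\coth y$. The term of order $\hbar^0$ in (33) is $12/\sinh^2y$, the familiar planar scaling function.

Wick's formula, applied to (32), expresses every other order through integrals of products of the kernel (29). On each simplex of ordered times, a product of $d$ kernels has denominator $(1-e^{-2y})^d$. Its numerator is a polynomial in the quantities $e^{-2\omega t}$, of degree at most $d$ in each, where $t$ runs over the gaps between consecutive times. Consequently, *in every genus, $\sinh^2y\cdot\mathcal F_h$ is a polynomial in $y$ and $c$*.

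*▷ The torus.* Let $I_m=\omega^{m+1}\int_0^r|\phi_t|^{2m}dt$. Formula (33) reads
$$\mathcal F_1=\frac{12}{\sinh^2y}\Big(\frac1{48}\,\mathbb EI_1+\frac7{216}\,\mathbb EI_3+\frac{25}{864}\operatorname{Var}I_2\Big).$$
The three integrals are elementary:
$$
\begin{aligned}
\mathbb EI_1&=\tfrac12(yc-1),\qquad \mathbb EI_3=\tfrac38\,y(5c^3-3c)-\tfrac{15}8c^2+\tfrac12,\\
\operatorname{Var}I_2&=\tfrac9{16}\,y^2(5c^2-1)(c^2-1)+\tfrac3{16}\,y(5c^3+c)-\tfrac{15}4c^2+1.
\end{aligned}
$$
For the case studied in [G10], we thus get
$$
\mathcal F_1=\frac{5}{384\sinh^2y}\Big(15y^2(5c^2-1)(c^2-1)+y(81c^3-19c)-156c^2+32\Big). \tag{34}
$$

*▷ Large distances.* The coefficients of $\log\big(\Psi(\hbar)\Psi(-\hbar)/\Psi(0)^2\big)$ are finite sums over connected Wick diagrams. Since $0\le\mathcal G(s,t)\le e^{-\omega|t-s|}/(2\omega)$, each of them is $O(y)$ as $y\to\infty$. By (34), the coefficient of $\hbar^2$ is asymptotic to $155y/2304$. Exponentiating gives, for each fixed $h\geq 1$,
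$$
\mathcal F_h(r,1)\sim\frac{48}{h!}\left(\frac{155\,y}{2304}\right)^he^{-2y},\qquad r\to\infty. \tag{35}
$$

*▷ Small distances.* This regime provides a check of (33), because its proof did not use equation (23). For a bridge of duration $1$ and $q_t=|\mathbf b_t|^2/2$, we have $\mathbb E\int q=\frac16$, $\operatorname{Var}\int q=\frac1{90}$ and $\mathbb E\int q^3=\frac3{70}$. For general $\mu$, these values give
$$
\frac8{r^2}\,\Psi(\hbar)\Psi(-\hbar)=\frac8{r^2}-4U+\frac65\,r^2\Big(U^2-\frac{\hbar^2}{12}U''\Big)+O(r^4).
$$
The term $-4U$ is the total mass in (24). Small balls have volume of order $r^4$, so the term in $r^2$ should vanish in positive genus. This is exactly the Painlevé I equation (23), with the correct constant.

## 6. Conclusion

The planar homographic recursion is the first order of a structure present in all genera. Handles only make its weights depend on the position along a lattice path, through shifts of the vertex and face weights in the distance-independent series.

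Several questions remain. We took the scaling limit for quadrangulations only, since they define the Brownian surfaces. We expect (18) to give the same limit for Eulerian triangulations, up to constants. It would also be natural to look for a bijective proof of (18). The two factors $Z^\pm$ suggest a decomposition along the two sides of a geodesic, and the integers $i_j$ may lead to a higher-genus version of the hull perimeters of [G16].

Arbitrary face degrees are not covered by our argument, and we do not know what becomes of the planar soliton formulas of [BDG] in higher genus. Finally, (33) is an identity of formal series in $\hbar$. One may ask whether an actual solution of Painlevé I, inserted into (30), defines a non-perturbative two-point function.

## Appendix A. Derivation of (4) and (26)

Write $F_h=F_h(g_1,g_2)$ and $\partial_i=\partial/\partial g_i$. The rooted maps corresponding to (2) are counted by $M_h=(1+\eta)(g_1\partial_1+g_2\partial_2+2h-2)F_h$. For a partial derivative $\partial$ of order $d$, we therefore have, on the diagonal $g_1=g_2=g$,
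$$
(1+\eta)\Big(g\frac d{dg}+2h-2+d\Big)\partial F_h=\partial M_h. \tag{36}
$$

*▷ Planar values.* The planar series have the following parametrizations [A]:
$$
\begin{array}{llll}
\eta=0:&g_1=p(1-p-q),&g_2=q(1-2p),&M_0=p^2q(1-2p-q),\\
\eta=1:&g_1=p(1-p-2q),&g_2=q(1-2p-q),&M_0=pq(1-2p-2q)-g_1g_2.
\end{array}
$$
Differentiation gives $(\partial_1M_0,\partial_2M_0)=(2pq,\,p^2)$ for $\eta=0$, and $(q-g_2,\,p-g_1)$ for $\eta=1$. We differentiate once more and integrate (36) along the diagonal $p=q$, where $g=p(1-(2+\eta)p)$. The result is
$$
\begin{aligned}
\partial_1\partial_2F_0&=-(2-\eta)\log\big(1-(1+\eta)p\big),\\
\partial_1(\partial_1+\partial_2)F_0&=(2-\eta)\log(p/g),\qquad \partial_2(\partial_1+\partial_2)F_0=\log(p/g).
\end{aligned}
$$
By (3),
$$\alpha_0=g^{2-\eta}e^{\partial_1^2F_0},\qquad \beta_0=g^{2-\eta}e^{\partial_1(\partial_1+\partial_2)F_0},\qquad \gamma_0=g^{3-\eta}e^{(\partial_1+\partial_2)^2F_0},$$
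and (4) follows.

*▷ Singular behavior.* Let $\eta=1$, and put $\chi=d+\frac52(h-1)$. In the range of (26), $\chi\ge\frac12$. The asymptotic number of maps and the elementary Abelian theorem give, as $g\uparrow\frac1{12}$,
$$g^{2h+d-2}\,(\partial_1+\partial_2)^dF_h\sim\tfrac12\,t_h\,\Gamma(\chi)\,(1-12g)^{-\chi}.$$
This is (26) summed over the $2^d$ derivatives of order $d$. It remains to show that any two of them differ by $o\big((1-12g)^{-\chi}\big)$.

Let $\mathcal J=(1-2p-2q)^2-4pq$ be the Jacobian of the parametrization. For $h\ge1$, the theorem of Arquès and Giorgetti [AG] states that $\mathcal J^{5h-3}M_h$ is a polynomial in $p$ and $q$. Moreover,
$$\mathcal J\,\partial_1=(1-2p-2q)\,\partial_p+2q\,\partial_q,\qquad \mathcal J\,\partial_2=2p\,\partial_p+(1-2p-2q)\,\partial_q.$$
These two vector fields coincide at the critical point $p=q=\frac16$, where $\mathcal J$ vanishes. By induction on $d$, the product $\mathcal J^{2\chi+2}\,\partial M_h$ is a polynomial whose value at this point depends only on $h$ and $d$. For $h=0$ the induction starts at $d=2$. There the three polynomials are $2q$, $1-2p-2q-\mathcal J$ and $2p$, and all have critical value $\frac13$.

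On the diagonal, $\mathcal J=(1-2p)\sqrt{1-12g}$. Two derivatives of $M_h$ of order $d$ therefore differ by $O\big((1-12g)^{-\chi-1/2}\big)$. Integrating (36) shows that the corresponding derivatives of $F_h$ differ by $o\big((1-12g)^{-\chi}\big)$. This proves (26).

## References

[A] D. Arquès, *Relations fonctionnelles et dénombrement des hypercartes planaires pointées*, Lecture Notes in Math. 1234 (1986); *Relations fonctionnelles et dénombrement des cartes pointées sur le tore*, J. Combin. Theory B 43 (1987).

[AB] M. Albenque, J. Bouttier, *Constellations and multicontinued fractions: application to Eulerian triangulations*, DMTCS Proc. AR (2012).

[AG] D. Arquès, A. Giorgetti, *Énumération des cartes pointées sur une surface orientable de genre quelconque en fonction des nombres de sommets et de faces*, J. Combin. Theory B 77 (1999).

[AW] J. Ambjørn, Y. Watabiki, *Scaling in quantum gravity*, Nucl. Phys. B 445 (1995).

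[BC] E. Bender, E. Canfield, *The asymptotic number of rooted maps on a surface*, J. Combin. Theory A 43 (1986).

[BDG] J. Bouttier, P. Di Francesco, E. Guitter, *Geodesic distance in planar graphs*, Nucl. Phys. B 663 (2003).

[BG] J. Bouttier, E. Guitter, *Planar maps and continued fractions*, Comm. Math. Phys. 309 (2012).

[BGR] E. Bender, Z. Gao, L. B. Richmond, *The map asymptotics constant $t_g$*, Electron. J. Combin. 15 (2008).

[BIZ] D. Bessis, C. Itzykson, J.-B. Zuber, *Quantum field theory techniques in graphical enumeration*, Adv. Appl. Math. 1 (1980).

[BM] J. Bettinelli, G. Miermont, *Compact Brownian surfaces II. Orientable surfaces*, arXiv:2212.12511.

[C10] G. Chapuy, *The structure of unicellular maps, and a connection between maps of positive genus and planar labelled trees*, Probab. Theory Related Fields 147 (2010).

[C19] G. Chapuy, *On tessellations of random maps and the $t_g$-recurrence*, Probab. Theory Related Fields 174 (2019), arXiv:1603.07714.

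[CC] S. Carrell, G. Chapuy, *Simple recurrence formulas to count maps on orientable surfaces*, J. Combin. Theory A 133 (2015).

[CMS] G. Chapuy, M. Marcus, G. Schaeffer, *A bijection for rooted maps on orientable surfaces*, SIAM J. Discrete Math. 23 (2009).

[D] F. Dyson, *The dynamics of a disordered linear chain*, Phys. Rev. 92 (1953).

[G10] E. Guitter, *Distance statistics in large toroidal maps*, J. Stat. Mech. (2010) P04018.

[G16] E. Guitter, *Eulerian triangulations: two-point function and hull perimeter statistics*, arXiv:1606.06532.

[H] W. Hoeffding, *Probability inequalities for sums of bounded random variables*, J. Amer. Statist. Assoc. 58 (1963).

[HSS] P. Hanlon, R. Stanley, J. Stembridge, *Some combinatorial aspects of the spectra of normally distributed random matrices*, Contemp. Math. 138 (1992).

[IK] N. Ishibashi, H. Kawai, *String field theory of noncritical strings*, Phys. Lett. B 314 (1993).

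[JR] A. Jevicki, J. Rodrigues, *Loop space Hamiltonians and field theory of non-critical strings*, Nucl. Phys. B 421 (1994).

[KZ] M. Kazarian, P. Zograf, *Virasoro constraints and topological recursion for Grothendieck's dessin counting*, Lett. Math. Phys. 105 (2015).

[L] T. Lions, *Typical distances in high-genus triangulations*, arXiv:2606.27357.

[LJ] Y. Le Jan, *Markov paths, loops and fields*, Lecture Notes in Math. 2026 (2011).

[LZ] S. Lando, A. Zvonkin, *Graphs on surfaces and their applications*, Springer (2004).

[MP] E. Marinari, G. Parisi, *The supersymmetric one-dimensional string*, Phys. Lett. B 240 (1990).
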